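\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\mre}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{An idempotent theorem for $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of the idempotent Fourier multipliers whose norm on $L^p$ of a compact abelian group is at most $cp/\log p$. Each is a finite sum of integer-valued multipliers that are constant on the cosets of a subgroup and supported on a $\Lambda(p)$ set in the quotient. The order $p/\log p$ is best possible. The result contains Cohen's idempotent theorem, and it shows that the norms of a Fourier projection are $O(\sqrt p)$ exactly when its symbol is a signed sum of Sidon sets lifted from quotient groups. As an application, we find all idempotent multipliers that are bounded on $H^\infty(\T^d)$.
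\end{abstract}

\maketitle

\section{Introduction}
This paper is about what a bound for the $L^p$ norm of a Fourier projection reveals about its set of frequencies. Let $G$ be a compact abelian group with dual group $\Gamma$. A real function $m$ on $\Gamma$ acts on trigonometric polynomials by
\[T_mf:=\sum_{\gamma\in\Gamma}m(\gamma)\widehat f(\gamma)\,\gamma,\]
and $\|m\|_{M_p}$ stands for the norm of $T_m$ on $L^p(G)$. We write $P_\Lambda$ for $T_m$ when $m=\one_\Lambda$. The norm is the same for $p$ and the conjugate exponent $p'$, so we consider only $p>2$.

There are two classical descriptions. Results of Rudin \cite{Rudin} and And\^o \cite{Ando} imply that $P_\Lambda$ has norm $1$ on $L^p$ if and only if $\Lambda$ is a coset. The idempotent theorem of Helson \cite{Helson53}, Rudin \cite{Rudin59}, and Cohen \cite{Cohen} says that $P_\Lambda$ is bounded on $L^\infty$ if and only if $\Lambda$ lies in the \emph{coset ring}, the Boolean algebra generated by the cosets. Quantitative versions are due to Green and Sanders \cite{GS,Sanders1}.

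Brevig, Ortega-Cerd\`a, and Seip \cite{BOS} solved the norm $1$ problem for the Hardy spaces $H^p(\T^d)$, and they point to the description of the bounded projections $P_\Lambda$ on $L^p(\T^d)$ as a difficult open problem. On $\mathbb R^d$ and on Lie groups, there are geometric results about the boundary of $\Lambda$ (see \cite{LO,PST}). In the discrete case, any description must accommodate the following thin sets, introduced by Rudin \cite{Rudin60}.

\begin{definition}
For a subset $E$ of $\Gamma$, let $\lambda_p(E)$ be the supremum of $\|f\|_p/\|f\|_2$ over the polynomials $f\ne0$ with spectrum in $E$. If it is finite, then $E$ is a \emph{$\Lambda(p)$ set}.
\end{definition}

The projection onto a $\Lambda(p)$ set is bounded on $L^p$, and so is the projection onto the inverse image of a $\Lambda(p)$ set in a quotient $\Gamma/H$. Our main result is that nothing else occurs until the norm reaches the order $p/\log p$.

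\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Suppose that $m\colon\Gamma\to\Z$ satisfies $0<\|m\|_{M_p}\le cp/\log p$ for some $2<p<\infty$. Then
\begin{equation}\label{eq:decomp}
m=m_1+\cdots+m_L,\qquad L\le66\|m\|_{M_p},
\end{equation}
where each $m_j$ is bounded, integer-valued, and constant on the cosets of a subgroup $H_j$, and its support $E_j\subseteq\Gamma/H_j$ is a $\Lambda(p)$ set. Moreover, there is a constant $A$, independent of $q$, such that
\begin{equation}\label{eq:norms}
A^{-1}\max_j\lambda_q(E_j)\le\|m\|_{M_q}\le A\max_j\lambda_q(E_j),\qquad 2<q\le\infty.
\end{equation}
\end{theorem}

Conversely, every sum of this kind is a bounded multiplier on $L^p$. Since $\lambda_\infty(E)$ is finite only for finite $E$, the case $q=\infty$ of \eqref{eq:norms} gives Cohen's theorem, which is not used in the proof.

The threshold has the right order: Example~\ref{ex:axes} is a projection on $L^p(\T^\infty)$ of norm $O(p/\log p)$ that has no decomposition \eqref{eq:decomp} with any finite $L$. On the circle, the conclusion fails for the Riesz projection, whose norm is $1/\sin(\pi/p)\sim p/\pi$ by \cite{HV}. We stress that our constant $c$ is small, so the theorem has content only for large $p$, and that we do not describe the projections of larger norm.

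For the circle, the result takes a simple form.

\begin{corollary}\label{cor:circle}
If $\Lambda\subseteq\Z$ and $P_\Lambda$ has norm at most $cp/\log p$ on $L^p(\T)$, then $\Lambda$ is the symmetric difference of a periodic set and a $\Lambda(p)$ set.
\end{corollary}

Recall that $E$ is a \emph{Sidon set} if every continuous function with spectrum in $E$ has an absolutely convergent Fourier series. By theorems of Rudin \cite[Sec.~5.7]{Rudin} and Pisier \cite{Pisier}, this holds if and only if $\lambda_q(E)=O(\sqrt q)$. Theorem~\ref{thm:main} joins this characterization to Cohen's.

\begin{corollary}\label{cor:sidon}
The norm of $P_\Lambda$ on $L^p(G)$ is $O(\sqrt p)$ as $p\to\infty$ if and only if $\one_\Lambda=\pm\one_{\Lambda_1}\pm\cdots\pm\one_{\Lambda_k}$, where each $\Lambda_j$ is the inverse image of a Sidon set in a quotient of $\Gamma$.
\end{corollary}

Our last result returns to the setting of \cite{BOS}, where it is shown that $P_\Lambda$ is a contraction on $H^\infty(\T^d)$ precisely when $\Lambda$ is the intersection of a coset with $\mathbb N_0^d$. We obtain the corresponding statement for bounded projections.

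\begin{theorem}\label{thm:hardy}
There is an absolute constant $c'>0$ such that the following are equivalent for every finite $d$ and every subset $\Lambda$ of $\mathbb N_0^d$.
\begin{enumerate}
\item[(a)] $P_\Lambda$ is bounded on $H^\infty(\T^d)$.
\item[(b)] $P_\Lambda$ has norm at most $c'\sqrt p$ on $H^p(\T^d)$ for some $2<p<\infty$.
\item[(c)] $\Lambda=\Lambda'\cap\mathbb N_0^d$ for a set $\Lambda'$ in the coset ring of $\Z^d$.
\end{enumerate}
\end{theorem}

For $d=1$, the equivalence of (a) and (c) is Helson's semi-idempotent theorem \cite{Helson55}. Kessler \cite{Kessler} extended it to the positive half of a totally ordered group, which does not cover $\mathbb N_0^d$ when $d\ge2$.

The main difficulty in proving Theorem~\ref{thm:main} is that $m$ need not be the Fourier transform of a measure. We retain the use of limits of translates, and of operations that lower the norm, from the proofs of Helson \cite{Helson55}, Cohen \cite{Cohen}, and It\^o and Amemiya \cite{IA}. In place of the measure, we use the weaker property of stability, or weak almost periodicity. See Conant \cite{Conant} for this notion and for the model theory from which our rank arguments are borrowed.

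The paper has four further sections. Section~\ref{sec:tests} supplies the test functions. Section~\ref{sec:stable} shows that integer-valued multipliers of small norm are stable. Section~\ref{sec:structure} contains the proofs of Theorem~\ref{thm:main} and its corollaries, and Section~\ref{sec:hardy} treats Hardy spaces.

\section{Lower bounds for multiplier norms}\label{sec:tests}

\subsection{Preliminaries}
A nonzero integer-valued multiplier has norm at least $1$. By taking $c$ and $c'$ small, we may therefore assume that $p$ exceeds any given absolute constant. Throughout the paper,
\[N:=\lfloor p\rfloor\qquad\text{and}\qquad n:=\lfloor p/\log p\rfloor.\]
We write $|A|$ for the normalized Haar measure of a set $A$, and $H^\perp$ for the annihilator of a subgroup $H$. Translation is denoted by $\tau_\gamma m:=m(\gamma+\cdot)$, and a function $\mu$ in $\ell^1(\Gamma)$ acts on $\ell^\infty(\Gamma)$ by $\mu m:=\sum_\gamma\mu(\gamma)\tau_\gamma m$.

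Multiplier norms do not increase under translations, pointwise limits, or multiplication by the indicator function of a coset. We use these facts, and the following form of de Leeuw's transference principle \cite{deLeeuw}, without further comment.

\begin{lemma}\label{lem:transfer}
If $\varphi\colon\Gamma'\to\Gamma$ is a homomorphism, then $\|m\circ\varphi\|_{M_q}\le\|m\|_{M_q}$, with equality if $\varphi$ is onto.
\end{lemma}
\begin{proof}
Let $\psi\colon G\to G'$ be dual to $\varphi$. For a polynomial $F$ on $G'$ and $z$ in $G'$, set $f_z(x):=F(z+\psi(x))$. Then
\begin{equation}\label{eq:transfer}
T_mf_z(x)=T_{m\circ\varphi}F(z+\psi(x)),
\end{equation}
and the inequality follows on taking norms first in $x$ and then in $z$. If $\varphi$ is onto, every polynomial on $G$ equals $f_0$ for some $F$. We get the reverse inequality by multiplying $F$ by $\psi(G)$-invariant functions that concentrate near $\psi(G)$.
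\end{proof}

For a given $F$, this proof of the inequality applies $T_m$ only to polynomials with spectrum in the image under $\varphi$ of the spectrum of $F$. We will need this in Section~\ref{sec:hardy}.

\begin{lemma}\label{lem:lambda}
Let $m\colon\Gamma\to\Z$ be bounded with support $E$, and let $2<q\le\infty$.
\begin{enumerate}
\item[(a)] We have $\|T_mf\|_2\le\lambda_q(E)\|m\|_\infty\|f\|_{q'}$, and so $\|m\|_{M_q}\le\lambda_q(E)\|m\|_\infty$.
\item[(b)] If $\|f\|_2\le B\|f\|_1$ for all polynomials with spectrum in $E$, then $\lambda_q(E)\le B\|m\|_{M_q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is dual to the definition of $\lambda_q(E)$. In (b), the norm of $T_m$ from $L^{q'}$ to $L^2$, and hence from $L^2$ to $L^q$, is at most $B\|m\|_{M_q}$. It remains to use that $|m|\ge1$ on $E$.
\end{proof}

A $\Lambda(p)$ set satisfies the hypothesis of (b), by H\"older's inequality. Finite unions of $\Lambda(p)$ sets are plainly $\Lambda(p)$ sets. Testing against a Dirichlet kernel shows that a $\Lambda(p)$ set contains $O(k^{2/p})$ points of any $k$-term progression whose step has infinite order.

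\subsection{Three families of test functions}
The Riesz product $\Pi_k(z):=\prod_{i=1}^k(1+\mre z_i)$ on $\T^k$ has mean $1$ and lies between $0$ and $2^k$. Hence $\|\Pi_k\|_{p'}\le2^{k/p}$.

Let $D$ be the set of vectors in $\{-1,0,1\}^N$ whose entries sum to $1$ and whose last nonzero entry is $1$. It contains the unit vectors $e_1,\dots,e_N$. The polynomial in the next proof is a Rudin--Shapiro construction used by Fournier \cite{Fournier}.

\begin{lemma}\label{lem:paley}
Let $k=1$ or $2$. Suppose that $M\colon D^k\to\Z$ is a nonzero constant on $\{e_1,\dots,e_N\}^k$ and vanishes elsewhere. Then $\|T_MF\|_p\ge(\sqrt N/8)^k\|F\|_p$ for some $F\neq0$ with spectrum in $D^k$.
\end{lemma}
\begin{proof}
Start from $f_0=0$ and $h_0=1$, and set
\[f_i:=f_{i-1}+N^{-1/2}z_ih_{i-1},\qquad h_i:=h_{i-1}-N^{-1/2}\overline{z_i}f_{i-1}.\]
Then $|f_N|^2+|h_N|^2=(1+1/N)^N<4$. The spectrum of $f_N$ lies in $D$, and its linear part is $\zeta:=N^{-1/2}\sum z_i$. Since $\langle\zeta,\Pi_N\rangle=\sqrt N/2$, we have $\|\zeta\|_p\ge\sqrt N/4$. Take $F=f_N$ or $F=f_N\otimes f_N$.
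\end{proof}

\begin{lemma}\label{lem:max}
Let $\varphi\colon\Gamma'\to\Gamma$ be a homomorphism, let $\gamma_1,\dots,\gamma_n$ be in $\Gamma$, and set $x_i:=(\tau_{\gamma_i}m)\circ\varphi$. Then every $g$ in $L^2(G')$ satisfies
\[\big\|\max_i|T_{x_i}g|\big\|_1\le2^{1+n/p}\|m\|_{M_p}\|g\|_{p'}.\]
\end{lemma}
\begin{proof}
Apply the multiplier $(\eta,k)\mapsto m(\varphi(\eta)+\sum k_i\gamma_i)$ on $\Gamma'\times\Z^n$ to $g\otimes\Pi_n$. The result $F$ has $L^1$ norm at most $2^{n/p}\|m\|_{M_p}\|g\|_{p'}$. The coefficient of $z_i$ in $F$ is $\frac12T_{x_i}g$, so $\max_i|T_{x_i}g|\le2\int_{\T^n}|F|\,dz$.
\end{proof}

The third estimate is modelled on the Poisson variables that are extremal in Rosenthal's inequality \cite{JSZ}.

\begin{lemma}\label{lem:poisson}
For $1\le i\le n$, suppose that $B_i\subseteq A_i\subseteq G$, that $|B_i|\ge\beta|A_i|>0$, and that $|\phi_i|\le\one_{A_i}$. Define
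\begin{equation}\label{eq:munu}
\mu_i:=\widehat{\phi_i}\,\overline{\widehat{\one_{B_i}}}/|B_i|\qquad\text{and}\qquad\nu_i:=\widehat{\one_{A_i}}\,\overline{\widehat{\one_{B_i}}}/|B_i|.
\end{equation}
Then
\[\sum_{i=1}^n\big\|(1-\nu_1)\cdots(1-\nu_{i-1})\mu_im\big\|_\infty\le66\,\beta^{-1/4}\|m\|_{M_p}.\]
\end{lemma}
\begin{proof}
Fix $i$ and drop it from the notation. Set $k:=\lceil1/(n|A|)\rceil$ and $\kappa:=(1-|A|)^{k-1}$, so that $\kappa\ge1-1/n$. Put $\theta:=(k-1)\widehat\phi(0)/(1-|A|)$, so that $|\theta|\le2/n$. (When $k=1$, we take $\kappa=1$ and $\theta=0$.) On $G^k$, define
\begin{gather*}
\Delta:=\prod_{j=1}^k\big(1-\one_A(t_j)\big),\qquad\Psi:=\frac1{k|B|}\sum_{j=1}^k\one_B(t_j),\\
\Phi:=\sum_{j=1}^k\phi(t_j)\prod_{l\ne j}\big(1-\one_A(t_l)\big)-\theta\Delta.
\end{gather*}
Then $|\Phi|\le1-\Delta+2/n$. Also $\|\Psi\|_1=1$ and $\|\Psi\|_2^2\le1+1/(k|B|)\le2n/\beta$, whence $\|\Psi\|_{p'}\le(2n/\beta)^{1/p}$.

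Integration in all variables but one turns $\Delta$ into $\kappa(1-\one_A)$ and $\Phi$ into $\kappa\phi$. As $\Psi$ is a sum of functions of one variable, it follows that
\[\gamma\mapsto\sum_{\eta_1+\cdots+\eta_k=\gamma}\widehat F(\eta)\overline{\widehat\Psi(\eta)}\]
equals $\delta_0$, $\kappa(\delta_0-\nu)$, and $\kappa\mu$ for $F=1$, $\Delta$, and $\Phi$, respectively.

On $G^{k_1}\times\cdots\times G^{k_n}$, set $g:=\Psi_1\otimes\cdots\otimes\Psi_n$ and
\[F_i:=\Delta_1\otimes\cdots\otimes\Delta_{i-1}\otimes\Phi_i\otimes1\otimes\cdots\otimes1.\]
Telescoping gives $\sum|F_i|\le3$. Let $\varphi$ be the sum of all coordinates, choose any $\gamma_1,\dots,\gamma_n$, and define $x_i$ as in Lemma~\ref{lem:max}. Then
\[\langle F_i,T_{x_i}g\rangle=\kappa_1\cdots\kappa_i\,\big[(1-\nu_1)\cdots(1-\nu_{i-1})\mu_im\big](\gamma_i).\]
Since $\kappa_1\cdots\kappa_i\ge1/4$, Lemma~\ref{lem:max} bounds the sum in the statement by $24(4n/\beta)^{n/p}\|m\|_{M_p}$. Finally, $(4n)^{n/p}\le e$ and $n/p\le1/4$.
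\end{proof}

\section{Stability of multipliers of small norm}\label{sec:stable}

\subsection{Stable functions}
\begin{definition}
A bounded function $x$ from $\Gamma$ to $\Z$ or $\Z^k$ is \emph{stable} if
\[\lim_i\lim_jx(a_i+b_j)=\lim_j\lim_ix(a_i+b_j)\]
for all sequences $(a_i)$ and $(b_j)$ in $\Gamma$ for which both sides exist.
\end{definition}

Let $X(x)$ be the pointwise closure of the set of translates of $x$. By Grothendieck's criterion \cite{Grothendieck}, $x$ is stable if and only if $X(x)$ is weakly compact in $\ell^\infty$. In that case, the weak and pointwise topologies agree on $X(x)$, and all its elements are stable. Integer combinations of stable functions are stable.

Every nonempty subset of a weakly compact set has nonempty relatively weakly open subsets of arbitrarily small norm diameter \cite{Namioka}. Distinct points of $X(x)$ are at distance at least $1$. Hence, if $x$ is stable, every nonempty subset of $X(x)$ has an isolated point, and every $y$ in $X(x)$ has a Cantor--Bendixson rank $\rho(y)$. This ordinal is invariant under translation, and $y$ has a neighborhood in which all other points have smaller rank. Two consequences are immediate.
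\begin{enumerate}
\item[(R1)] On a nonempty closed subset of $X(x)$, the rank attains a maximum, and does so at finitely many points.
\item[(R2)] If a net of translates of $y$ converges to $y'$, then $\rho(y')\ge\rho(y)$. Equality holds only if the net is eventually equal to $y'$.
\end{enumerate}

\subsection{The norm of an unstable multiplier}
Sanders \cite{Sanders2} used triangular truncation to obtain quantitative stability for transforms of idempotent measures. For unstable multipliers on $L^p$, that idea gives a lower bound of order $\log p$. We use it to show that the commutators of a nearly minimal unstable multiplier are stable, and then obtain a much larger bound from their structure.

\begin{theorem}\label{thm:stable}
If $m\colon\Gamma\to\Z$ is not stable, then $\|m\|_{M_p}\ge n/648$.
\end{theorem}
\begin{proof}
Let $K_*\geq 1$ be the infimum of $\|m\|_{M_p}$ over all unstable integer-valued functions on all discrete abelian groups. We may assume it is finite, and we choose such an $m$ of norm $K\le2K_*$. It suffices to prove that $K\ge n/324$, so we may also assume that $K\le p$.

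Let $(a_i)$ and $(b_i)$ witness the instability. We call the elements of $\Z^2$ \emph{letters}, we set $a:=(1,0)$ and $b:=(0,1)$, and we write words by juxtaposition. For a letter $\ell=(k,l)$, put $\ell(i):=ka_i+lb_i$. Taking limits along a fixed free ultrafilter, define
\[W(\ell_1\cdots\ell_r):=\lim_{i_1}\cdots\lim_{i_r}m\big(\ell_1(i_1)+\cdots+\ell_r(i_r)\big).\]
Then $W(ab)\ne W(ba)$, and the following holds.
\begin{enumerate}
\item[(W)] $W$ is integer-valued and unaffected by inserting the letter $0$. Its restriction to words of length $r$ is a multiplier on $(\Z^2)^r$ of norm at most $K$.
\end{enumerate}
Let $\Sigma$ be the group of finitely supported sequences of letters, which we read as words. For signs $\varepsilon$ and $\varepsilon'$, set
\[C_{\varepsilon\varepsilon'}(u,v):=W\big(u(\varepsilon a)(\varepsilon'b)v\big)-W\big(u(\varepsilon'b)(\varepsilon a)v\big).\]
These are the components of a function $C\colon\Sigma\times\Sigma\to\Z^4$ with $C(0,0)\neq0$, which we call the \emph{commutator} of $W$.

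\subsubsection*{The commutator is stable}
Consider the multiplier
\[M(u,v,k,l):=W\big(u\,(\varepsilon k_1a)(\varepsilon'l_1b)\cdots(\varepsilon k_Na)(\varepsilon'l_Nb)\,v\big)\]
on $\Sigma^2\times\Z^{2N}$, and let $F(z,w):=\sum_{i\ne j}z_iw_j/(j-i)$. Hilbert's inequality gives $|F|\le\pi N$. If $h$ is a polynomial on the dual of $\Sigma^2$, then
\[\int_{\T^{2N}}T_M(h\otimes F)\,\Pi_{2N}\,dz\,dw=\frac14\Big(\sum_{i<j}\frac1{j-i}\Big)T_{C_{\varepsilon\varepsilon'}}h.\]
The sum is at least $N(\log N-1)$, so
\[\|C_{\varepsilon\varepsilon'}\|_{M_p}\le\frac{16\pi K}{\log N-1}<\frac K2\le K_*.\]
Hence $C$ is stable.

For words $u_0$ and $v_0$, set $C^{u_0,v_0}(u,v):=C(uu_0,vv_0)$. Placing $u_0$ and $v_0$ further and further out, we see that this function lies in $X(C)$ and is therefore stable. Apply the definition of stability to it, with a letter $\ell$ in position $i$ and a letter $\ell'$ in position $j$. This gives $C(u\ell\ell'u_0,v)=C(u\ell'\ell u_0,v)$, and likewise in the second variable. Thus $C(u,v)$ is unchanged when the letters of $u$, or those of $v$, are permuted.

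It follows that $C^{u_0,v_0}$ is the commutator of $w\mapsto W(u_0wv_0)$. Let $Y$ be the closure of the set of all $C^{u_0,v_0}$. By compactness, every element of $Y$ is the commutator of a function satisfying (W). Using (R1), we may replace $W$ by such a function and assume that \emph{$C$ has maximal rank among the elements of $Y$ that do not vanish at $(0,0)$}. The new $C$ has the same permutation invariance, and its functions $C^{u_0,v_0}$ still belong to $Y$.

\subsubsection*{Case 1}
Suppose that $C(u,v)=0$ whenever $u$ or $v$ contains one of the letters $\pm a,\pm b$. The multiplier
\begin{multline*}
M(k,l):=W\big((k_1a)\cdots(k_Na)(l_1b)\cdots(l_Nb)\big)\\
-W\big((l_1b)\cdots(l_Nb)(k_1a)\cdots(k_Na)\big)
\end{multline*}
has norm at most $2K$. Changing the signs of $a$ and $b$ if necessary, we may assume that $C_{++}(0,0)\ne0$. For $(k,l)$ in $D^2$, pass from the first word to the second by transposing adjacent letters. This shows that $M(k,l)=C_{++}(0,0)$ if $k$ and $l$ are unit vectors, and that $M(k,l)=0$ otherwise. Lemma~\ref{lem:paley} gives $2K\ge N/64$, which is more than enough.

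\subsubsection*{Case 2}
Suppose that $C(u_0,v_0)\ne0$, where $u_0$ or $v_0$ contains a letter $\ell$ from $\{\pm a,\pm b\}$. Reading words backwards preserves (W), so we may assume that it is $u_0$. By maximality, $\rho(C^{u_0,v_0})\le\rho(C)$. Now $C^{u_0,v_0}$ is a limit of translates of $C^{\ell,0}$, and $C^{\ell,0}$ is the limit of the translates of $C$ by the letter $\ell$ in position $i$. By (R2), the latter translates coincide for all large $i$. Hence $C$ is invariant under adding $\ell$ in one remote position and $-\ell$ in another, and so under all multiples of this translation.

After interchanging $a$ and $b$ or changing their signs, and writing $C$ for $C_{++}$ from now on, we have $C(0,0)\ne0$ and
\begin{equation}\label{eq:cancel}
C\big(u(ka)(-ka),v\big)=C(u,v)\qquad\text{for all $u$, $v$, and $k\in\Z$}.
\end{equation}
We claim that $C(u(-a),av)\ne C(u,v)$ for some $u$ and $v$. If not, then \eqref{eq:cancel} gives $C(u,av)=C(ua,v)$ for all $u$ and $v$. With powers denoting repetition, we get
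\begin{align*}
W\big((-a)^{j-1}a^jb\big)-W\big((-a)^{j-1}ba^j\big)&=\sum_{i=0}^{j-1}C\big((-a)^{j-1}a^i,a^{j-1-i}\big)\\
&=jC(0,0)
\end{align*}
for every $j$, although $W$ is bounded.

Fix $u$ and $v$ as in the claim, and set $y(k):=C(u(-ka),(ka)v)$. Then $\|y\|_{M_p}\le2K$ and $y(0)\ne y(1)$. Let $I:=\{e^{i\theta}:|\theta|\le p^{-2}\}$, $g:=\one_I/|I|$, and $h:=T_yg$. We have $\|g\|_{p'}=(\pi p^2)^{1/p}\le2$, so $\|h\|_1\le4K$. Consequently,
\[1-\frac{2K}{p^2}\le|y(0)-y(1)\widehat g(1)|=\Big|\int_\T(1-\overline z)h\Big|\le\frac{4K}{p^2}+2\int_{\T\setminus I}|h|,\]
and so $\int_{\T\setminus I}|h|\ge1/4$.

For $1\le t\le n$, define a multiplier on $\Z^n$ by
\[y_t(k):=C\big(u\,(-k_1a)\cdots(-k_na)\,(k_1a)\cdots(k_{t-1}a),\ (k_ta)\cdots(k_na)\,v\big).\]
By \eqref{eq:cancel}, $y_t(k_1,\dots,k_t,0,\dots,0)=y(k_t)$. Integrating $T_{y_t}g^{\otimes n}$ in its last $n-t$ variables therefore gives $g^{\otimes(t-1)}\otimes h$. It follows that the integral of $|T_{y_t}g^{\otimes n}|$ over $I^{t-1}\times(\T\setminus I)\times\T^{n-t}$ is at least $1/4$. These $n$ sets are disjoint.

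On the other hand, each $y_t$ is a difference of two functions $(\tau_\gamma W)\circ\varphi$, with a homomorphism $\varphi$ that does not depend on $t$. Indeed, let $\varphi(k)$ be the word $(-k_1a)\cdots(-k_na)(k_1a)\cdots(k_na)$, padded with zeros at both ends and with two zeros in front of each $k_ta$, and let $\gamma$ fill in $u$, $v$, and either $ab$ or $ba$. Two applications of Lemma~\ref{lem:max} give
\[\frac n4\le\big\|\max_t|T_{y_t}g^{\otimes n}|\big\|_1\le4K(2\pi p^2)^{n/p}\le4e^3K\le81K.\qedhere\]
\end{proof}

\section{The structure of multipliers of small norm}\label{sec:structure}

\subsection{Overview}
Let $m$ be as in Theorem~\ref{thm:main}, and set $K:=\|m\|_{M_p}$. By taking $c$ small, we make $K/n$ smaller than any given absolute constant. In particular, $m$ is stable by Theorem~\ref{thm:stable}. We use Lemma~\ref{lem:poisson} twice: first to find the subgroups $H_j$, and then to show that the supports $E_j$ are $\Lambda(p)$ sets.

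\subsection{Finding the subgroups}
We rely on Eberlein's ergodic theorem \cite{Eberlein}. If the translates of $x$ are relatively weakly compact in $\ell^\infty(\Gamma)$ and $H$ is a subgroup, then the closed convex hull of the $H$-translates of $x$ contains exactly one $H$-invariant function $\mathcal A_Hx$. Moreover, $\nu x\to\mathcal A_Hx$ uniformly along any asymptotically invariant net of probability measures $\nu$ on $H$. Thus $\mathcal A_H$ is a linear contraction that commutes with translations, and $\mathcal A_H\mathcal A_{H'}=\mathcal A_{H+H'}$.

\begin{lemma}\label{lem:Q}
If $x$ is stable, then $\mathcal A_{H'}x$ is one and the same element of $X(x)$ for all sufficiently small subgroups $H'$ of finite index in $H$.
\end{lemma}
\begin{proof}
By (R1), the closure of the $H$-orbit of $x$ has finitely many points of maximal rank. They are permuted by $H$, so a subgroup $H_0$ of finite index fixes them all. If $H'$ has finite index in $H_0$, then finitely many translates of the closure of the $H'$-orbit cover the closure of the $H$-orbit. The former thus contains one of these points $y$, and $\mathcal A_{H'}x=y=\mathcal A_{H_0}x$.
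\end{proof}

We denote this element by $Q_Hx$. The operators $Q_H$ are additive on stable functions, and $Q_HQ_{H'}=Q_{H+H'}$. Write $H\preceq H'$ if $H\cap H'$ has finite index in $H$. Then $Q_Hx=x$ if and only if $H\preceq\{\gamma:\tau_\gamma x=x\}$.

For subgroups $V_1,V_2,\dots$ of $\Gamma$, set
\begin{equation}\label{eq:pieces}
m_i:=(1-Q_{V_1})\cdots(1-Q_{V_{i-1}})Q_{V_i}m.
\end{equation}
We claim that
\begin{equation}\label{eq:chain}
\|m_1\|_\infty+\cdots+\|m_n\|_\infty\le66K.
\end{equation}
Passing to subgroups of finite index, we may replace each $Q_{V_i}$ by $\mathcal A_{V_i}$. In Lemma~\ref{lem:poisson}, let $A_i=B_i$ be the inverse image of a neighborhood of $0$ in $G/V_i^\perp$, and let $\phi_i=\one_{A_i}$. Then $\mu_i=\nu_i$ is a probability measure on $V_i$, and $\|\tau_\gamma\nu_i-\nu_i\|_1\le2\sup_{A_i}|\gamma-1|$ for $\gamma$ in $V_i$. Shrinking the neighborhoods proves \eqref{eq:chain}.

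Consider sequences $V_1,\dots,V_L$ for which none of $m_1,\dots,m_L$ is zero. Since $66K<n$ and the $m_i$ are integer-valued, \eqref{eq:chain} forces $L\le66K$. We fix such a sequence of maximal length. Then $m=m_1+\cdots+m_L$, for otherwise we could append the trivial subgroup. Inserting $V_i+H$ in front of $V_i$ replaces $m_i$ by the two functions $Q_Hm_i$ and $m_i-Q_Hm_i$, and changes nothing else. By maximality, one of the two is zero. If $S_i$ denotes the group of periods of $m_i$, this means that
\begin{equation}\label{eq:atom}
Q_Hm_i=\begin{cases}m_i&\text{if }H\preceq S_i,\\0&\text{otherwise.}\end{cases}
\end{equation}
For $j>i$, we have $Q_{V_i}m_i=m_i$ and $Q_{V_i}m_j=0$, so $S_i\not\preceq S_j$. Define
\[I_i:=\{j<i:S_i\preceq S_j\}\qquad\text{and}\qquad H_i:=S_i\cap\bigcap_{j\in I_i}S_j.\]
Then $H_i$ has finite index in $S_i$, and $H_i\subseteq H_j$ for $j$ in $I_i$.

\subsection{The supports}\label{subsec:supports}
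For an ultrafilter $s$ on $\Gamma$, let $sx$ be the pointwise limit of $\tau_\gamma x$ along $s$, and let $\overline s$ be the image of $s$ under $\gamma\mapsto-\gamma$. If $x$ is stable, then $sx$ is also a weak limit. Since each $s$ is a bounded linear operator that commutes with translations, it follows that these operators commute with each other on stable functions.

We prove the following two statements together, by induction on $i$.
\begin{enumerate}
\item[(A)] If neither $s_1$ nor $s_2$ contains a coset of $H_i$, then $s_1s_2m_i=0$.
\item[(B)] The support $E_i$ of $m_i$ in $\Gamma/H_i$ is a $\Lambda(p)$ set.
\end{enumerate}
Fix $i$ and write $r:=m_i$. By \eqref{eq:atom},
\begin{equation}\label{eq:tilde}
\widetilde m:=Q_{H_i}m=r+\sum_{j\in I_i}m_j,
\end{equation}
and $\|\widetilde m\|_{M_p}\le K$. Each term has finite multiplier norm by \eqref{eq:pieces}. All terms are $H_i$-invariant, so we pass to $\Gamma/H_i$ and assume that $H_i=\{0\}$. Then \eqref{eq:atom} shows that $\mathcal A_Hr=0$ for every infinite subgroup $H$. By weak continuity, $\mathcal A_H$ vanishes on $X(r)$. Hence no nonzero element of $X(r)$ has infinitely many periods.

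\begin{proof}[Proof of \textup{(A)}]
Suppose that $s_1s_2r\ne0$ for free ultrafilters $s_1$ and $s_2$. Among the $x$ in $X(s_1s_2r)$ with $x(0)\ne0$, choose one of maximal rank. For every $\gamma$ in its support, $\tau_\gamma x$ is another such point. There are finitely many of these by (R1), and $x$ has finitely many periods. Thus $x$ has finite support.

Write $x=\sigma s_1s_2r$ for an ultrafilter $\sigma$, and set
\[m':=(1-s_1\overline{s_1})(1-s_2\overline{s_2})\sigma\widetilde m.\]
We claim that $s_1s_2m'=x$. If one of $s_1,s_2$ contains a coset of $H_j$, then the corresponding factor $1-s\overline s$ annihilates $m_j$. If neither does, then $s_1s_2m_j=0$ by induction. The claim follows because free ultrafilters annihilate $x$.

Let $M(k,l)$ be the iterated limit of $m'(\sum k_jt_j+\sum l_jt_j')$, where $t_1,\dots,t_N$ run along $s_1$ and $t_1',\dots,t_N'$ along $s_2$. Then $\|M\|_{M_p}\le4K$. If $k$ and $l$ are in $D$ and have $\alpha$ and $\alpha'$ negative entries, then $M(k,l)=(s_1\overline{s_1})^\alpha(s_2\overline{s_2})^{\alpha'}x(0)$. This is $x(0)$ if $\alpha=\alpha'=0$, and zero otherwise. Lemma~\ref{lem:paley} gives the contradiction $4K\ge N/64$.
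\end{proof}

It follows from (A) that $sr$ has finite support for every free ultrafilter $s$.

\begin{proof}[Proof of \textup{(B)}]
Suppose that (B) fails. Then some level set $E=\{r=v\}$ with $v\ne0$ is not a $\Lambda(p)$ set. Since $\one_E$ is a polynomial in $r$, we have $\|\one_E\|_{M_p}<\infty$. Choose a maximal subset $J$ of $I_i$ such that
\[\sup_\gamma\lambda_p\big(E\cap(\gamma+H)\big)=\infty\qquad\text{for}\qquad H:=\bigcap_{j\in J}H_j,\]
where $H=\Gamma$ if $J$ is empty. Put $J':=I_i\setminus J$. Let $R$ be a large parameter, on which the implied constants below do not depend.

\subsubsection*{A concentrated function}
By Lemma~\ref{lem:lambda} (b), there are a point $\gamma$ and a polynomial $f$ with spectrum in $(E-\gamma)\cap H$ such that $\|f\|_2=1$ and $\|f\|_1\le R^{-2}$. The self-adjoint operator $T:=T_{\tau_\gamma r}$ satisfies $Tf=vf$.

For $j$ in $J'$, let $\mathbb E_j$ denote averaging over the cosets of $H_j^\perp$. Then $\mathbb E_j|f|^2=\sum_\alpha|f_\alpha|^2$, where the $f_\alpha$ are the parts of $f$ on the cosets of $H\cap H_j$. By the maximality of $J$,
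\[\big\|\mathbb E_j|f|^2\big\|_2\le\sum_\alpha\|f_\alpha\|_4^2=O(1).\]
Let $\Omega$ be the set where $|f|>R$ and $\mathbb E_j|f|^2\le R$ for all $j$ in $J'$. It is $H^\perp$-invariant, and Chebyshev's inequality gives
\begin{equation}\label{eq:omega}
\int_{G\setminus\Omega}|f|^2=O(1/R),\qquad|\Omega|\le R^{-2},\qquad\mathbb E_j\one_\Omega\le1/R\quad(j\in J').
\end{equation}
In particular, $|\langle T(f\one_\Omega),f\one_\Omega\rangle|\ge1/2$ for large $R$.

\subsubsection*{Selection of two levels}
Let $\Omega_k$ be the part of $\Omega$ where $2^{k-1}<|f|\le2^k$, and set $f_k:=2^{-k}f\one_{\Omega_k}$. The numbers $w_k:=4^k|\Omega_k|$ sum to at most $4$. Let $\delta$ be the least number such that
\[|\langle Tf_k,f_l\rangle|\le\delta|\Omega_k|^{1/4}|\Omega_l|^{3/4}\]
whenever $|\Omega_l|\le|\Omega_k|$. As $T$ is self-adjoint, this inequality then holds for all $k$ and $l$. Hence, by H\"older's inequality,
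\[\frac12\le2\delta\sum_{k\le l}2^{(k-l)/2}w_k^{1/4}w_l^{3/4}\le28\delta.\]
Fix $k$ and $l$ with $0<|\Omega_l|\le|\Omega_k|$ for which $\delta$ is attained, and put $\phi:=f_k$. Let $B$ be the part of $\Omega_l$ where $T\phi$ lies in a suitably chosen quadrant, and let $A:=\Omega_k\cup B$. Then $A$, $B$, and $\phi$ are $H^\perp$-invariant, and
\[\Big|\int_BT\phi\Big|\ge\frac1{400}|A|^{1/4}|B|^{3/4}.\]
The left-hand side is at most $\|r\|_{M_p}|A|^{1/p}|B|^{1/p'}$. Since $p>4$, the ratio $|B|/|A|$ is bounded below independently of $R$. We let $R\to\infty$ through a sequence on which $\beta\le|B|/|A|\le2\beta$ for a fixed $\beta>0$.

\subsubsection*{Final part}
Define $\mu_R$ and $\nu_R$ from $A$, $B$, and $\phi$ by \eqref{eq:munu}, and write $\gamma_R$ for $\gamma$. Both functions have $\ell^1$ norm at most $\beta^{-1/2}$ and supremum norm at most $R^{-2}$, and
\begin{equation}\label{eq:large}
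|\mu_Rr(\gamma_R)|\ge(2\beta)^{-1/4}/400.
\end{equation}
For $2\le k\le n$, we compute the limit of
\begin{equation}\label{eq:term}
\big[(1-\nu_{R_1})\cdots(1-\nu_{R_{k-1}})\mu_{R_k}\widetilde m\big](\gamma_{R_k})
\end{equation}
as first $R_n$, then $R_{n-1}$, and so on tend to $\infty$ along a fixed ultrafilter. We treat the terms of \eqref{eq:tilde} separately.

If $j$ is in $J$, then $(1-\nu_R)m_j=0$, because $\nu_R$ has sum $1$ and is supported on $H\subseteq H_j$.

If $j$ is in $J'$, then by \eqref{eq:transfer} every translate of $m_j$ acts separately on each coset of $H_j^\perp$, as a multiplier supported on a translate of the $\Lambda(p)$ set $E_j$. On each coset, apply Lemma~\ref{lem:lambda} (a), H\"older's inequality, and the last part of \eqref{eq:omega}. This gives $\|T_{\tau_tm_j}\phi\|_2=O(R^{1/p-1/2})\|\phi\|_2$ uniformly in $t$. Hence $\|\mu_Rm_j\|_\infty\to0$.

It remains to consider $r$. Regard $\mu_R$, shifted by $\gamma_R$, as a measure on the compact space of ultrafilters on $\Gamma$, and let $\omega$ be the weak-$*$ limit of these measures. It vanishes at each point of the open discrete set $\Gamma$, so by regularity it is carried by the free ultrafilters. The function
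\[y(t):=\lim_R\mu_Rr(\gamma_R+t)=\int sr(t)\,d\omega(s)\]
therefore lies in $c_0(\Gamma)$, by (A) and dominated convergence along sequences of distinct points $t$. It follows that $\|\nu_Ry\|_\infty\to0$.

The limit of \eqref{eq:term} is thus $y(0)$. Lemma~\ref{lem:poisson} and \eqref{eq:large} now give
\[(n-1)(2\beta)^{-1/4}/400\le66\,\beta^{-1/4}K,\]
which is impossible when $c$ is small.
\end{proof}

\subsection{Conclusions and an example}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have established \eqref{eq:decomp}. The upper bound in \eqref{eq:norms} comes from Lemma~\ref{lem:transfer} and Lemma~\ref{lem:lambda} (a). By \eqref{eq:pieces}, $m_j$ is a signed sum of $2^{j-1}$ elements of $X(m)$. Thus $\|m_j\|_{M_q}\le2^{j-1}\|m\|_{M_q}$ for every $q$, and Lemma~\ref{lem:lambda} (b) gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
The terms of \eqref{eq:decomp} with $H_j\ne\{0\}$ add up to a periodic function that agrees with $\one_\Lambda$ outside a $\Lambda(p)$ set. That set contains no residue class, so the periodic function takes only the values $0$ and $1$.
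\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sidon}]
If the norms are $O(\sqrt p)$, then Theorem~\ref{thm:main} applies for large $p$. By \eqref{eq:norms} and Pisier's theorem, each $E_j$ is a Sidon set, and we split each $m_j$ according to its values. The converse follows from Rudin's theorem, Lemma~\ref{lem:transfer}, and Lemma~\ref{lem:lambda} (a).
\end{proof}

\begin{example}\label{ex:axes}
Let $G=\T^\infty$, and let $\Lambda$ be the union of the coordinate axes $\Z e_k$. (On Dirichlet series, $P_\Lambda$ retains the constant term and the prime powers.) Then $P_\Lambda f=\widehat f(0)+\sum f_k$, where $f_k$ has mean zero and depends only on $z_k$. Interpolation between $p=2$ and $p=\infty$ gives $(\sum\|f_k\|_p^p)^{1/p}\le2\|f\|_p$. Rosenthal's inequality, with the constant of Johnson, Schechtman, and Zinn \cite{JSZ}, states that
\[\Big\|\sum f_k\Big\|_p\le\frac{C_0p}{\log p}\max\Big(\Big\|\sum f_k\Big\|_2,\Big(\sum\|f_k\|_p^p\Big)^{1/p}\Big)\]
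for an absolute constant $C_0$. Hence $\|\one_\Lambda\|_{M_p}=O(p/\log p)$.

Suppose that $\one_\Lambda=m_1+\cdots+m_L$ with the $m_j$ as in Theorem~\ref{thm:main}. Given $k$, choose a nonzero multiple $\gamma$ of $e_k$ whose image in each $\Gamma/H_j$ is either zero or of infinite order. The Ces\`aro means of $\tau_{l\gamma}m_j$, $l=1,2,\dots$, tend pointwise to $m_j$ in the first case and to $0$ in the second. Those of $\tau_{l\gamma}\one_\Lambda$ tend to $\one_{\Z e_k}$. So each of the infinitely many functions $\one_{\Z e_k}$ is a subsum of $m_1+\cdots+m_L$, which is absurd.
\end{example}

We do not know of a similar example on the circle.

\begin{problem}
Does Corollary~\ref{cor:circle} hold with $cp$ in place of $cp/\log p$?
\end{problem}

\section{Bounded projections on \texorpdfstring{$H^p(\T^d)$}{Hp(Td)}}\label{sec:hardy}

We fix $c'\le c$ so small that $2c'\sqrt p<\sqrt N/8$. By a \emph{coset function} we mean a finite integer combination of indicator functions of cosets. These form a ring, and their level sets lie in the coset ring.

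\begin{lemma}\label{lem:finite}
If $m\colon\Z^d\to\Z$ and $\|m\|_{M_p}\le c'\sqrt p$, then $m$ is a coset function.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:main} applies. Suppose that $i$ is the first index for which $E_i$ is infinite, and adopt the notation of Section~\ref{subsec:supports}. Let $s$ be a free ultrafilter containing $E_i$, so that $sr(0)\ne0$. For $j$ in $I_i$, either $s$ contains a coset of $H_j$ or $sm_j=0$. In both cases $s\overline s\,sm_j=sm_j$.

Let $M(k)$ be the iterated limit of $\widetilde m(k_1t_1+\cdots+k_Nt_N)$ along $s$. By (A), $M$ has a constant value $v$ on $D\setminus\{e_1,\dots,e_N\}$ and the value $v+sr(0)$ at the unit vectors. Since $\|M-v\|_{M_p}\le2c'\sqrt p$, this contradicts Lemma~\ref{lem:paley}.
\end{proof}

To allow induction on the dimension, we replace $\mathbb N_0^d$ by a polyhedron. Hyperplanes are understood to be affine and rational. Note that a coset function on $\Z^d$ agrees with a periodic function outside finitely many hyperplanes.

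\begin{lemma}\label{lem:polyhedron}
Let $P$ be the set of solutions in $\Z^d$ of finitely many linear inequalities with integer coefficients. Suppose that $m\colon P\to\Z$ satisfies $\|T_mf\|_p\le c'\sqrt p\,\|f\|_p$ for all polynomials with spectrum in $P$. Then $m$ is the restriction of a coset function.
\end{lemma}
\begin{proof}
The case $d=0$ is trivial, and by induction the conclusion holds on each hyperplane. It therefore suffices to show that $m$ agrees with a periodic function outside finitely many hyperplanes.

Call an ultrafilter on $\Z^d$ \emph{generic} if it contains $P$ and no hyperplane. A generic $s$ contains every translate of $P$, since $P\setminus(P-\gamma)$ lies in finitely many hyperplanes. Thus $x:=sm$ is defined on all of $\Z^d$ and has multiplier norm at most $c'\sqrt p$. By Lemma~\ref{lem:finite}, it agrees with a periodic function $x_0$ outside finitely many hyperplanes.

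We claim that $x=x_0$. Fix $\gamma$, and for $k$ in $D$ define
\[M(k):=\lim_{t_1}\cdots\lim_{t_N}m(\gamma+k_1t_1+\cdots+k_Nt_N),\]
with all limits along $s$. The argument is eventually in $P$, because the last nonzero entry of $k$ is $1$. By the remark after Lemma~\ref{lem:transfer}, $T_M$ has norm at most $c'\sqrt p$ on polynomials with spectrum in $D$. If $k$ has $\alpha$ negative entries, then $M(k)=(s\overline s)^\alpha x(\gamma)$, which equals $x_0(\gamma)$ when $\alpha\ge1$. Lemma~\ref{lem:paley}, applied to $M-x_0(\gamma)$, shows that $x(\gamma)=x_0(\gamma)$.

The functions $sm$ with $s$ generic thus form a compact translation invariant set $Y$ of periodic functions. This set is finite. Indeed, suppose that distinct elements $x_k$ converge to an element of period $q$. Call $\gamma$ a \emph{$q$-defect} of a function if its values at $\gamma$ and $\gamma+qe_j$ differ for some $j$. For large $k$, the function $x_k$ has $q$-defects, and one nearest to the origin, $\gamma_k$, tends to infinity. A cluster point of $\tau_{\gamma_k}x_k$ then has a $q$-defect at $0$ and none in some open half-space. This is impossible for a periodic function.

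Let $q$ be a common period of the elements of $Y$. No generic ultrafilter contains the set of $q$-defects of $m$, so this set lies in finitely many hyperplanes. Let $\ell_1,\dots,\ell_r$ be the linear forms defining these hyperplanes and those defining $P$. Their kernels cut $\mathbb R^d$ into open convex cones, which we call chambers. For a chamber $U$, let $U_R$ be the set of its lattice points where all $|\ell_j|>R$. When $R$ is large, $U_R$ is contained in $P$ if $U$ satisfies the homogeneous parts of the inequalities defining $P$, and is disjoint from $P$ otherwise.

Consider a chamber $U$ of the first kind. For large $R$, any two points of $U_R$ that are congruent modulo $q$ are joined by a path in $P$ with steps $\pm qe_j$ that stays near the segment between them and avoids all defects. Hence $m$ agrees on $U_R$ with a $q$-periodic function $y_U$.

Suppose that two such chambers $U$ and $U'$ share a facet, and choose $\gamma$ in $q\Z^d$ in its relative interior. A cluster point of $\tau_{k\gamma}m$ as $k\to\infty$ is defined on all of $\Z^d$. It equals $y_U$ on one half-space and $y_{U'}$ on another, and it is a coset function by Lemma~\ref{lem:finite}. Thus $y_U=y_{U'}$. The chambers of the first kind subdivide a convex cone, so they are connected through common facets, and all the $y_U$ coincide. Since the sets $U_R$ cover $P$ apart from finitely many hyperplanes, we are done.
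\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
If (a) holds, then the functional $f\mapsto P_\Lambda f(1,\dots,1)$ on analytic polynomials is represented by a measure. Hence $P_\Lambda$ is convolution by a measure, its norms on $H^p(\T^d)$ are bounded in $p$, and (b) follows. Lemma~\ref{lem:polyhedron} with $P=\mathbb N_0^d$ shows that (b) implies (c). Finally, (c) implies (a) because $\one_{\Lambda'}$ is the Fourier transform of a measure.
\end{proof}

\end{document}
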